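\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\nabla}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{On manifolds with Ricci curvature bounded below\\ in the spectral sense}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop a comparison theory for complete $n$-manifolds, $n\geq3$, under the sole assumption $\lambda_1(-\gamma\Delta+\Ric)\geq\lambda$. For every $\gamma>0$, volume doubling can fail for geodesic balls. We show that for $\gamma<\frac1{n-1}+\frac1{n-2}$ the classical theory is restored by replacing the geodesic distance with the distance $d_p$, $p=2n-2$, while keeping the Riemannian volume and Laplacian. We prove a Bishop--Gromov monotonicity, volume doubling, a Euclidean volume bound, Harnack and Poincar\'e inequalities, and upper and lower heat kernel bounds. The constants depend only on $n$ and $\gamma$, and the range of $\gamma$ in the volume comparison is sharp in every dimension. For $\lambda\geq0$, the consequences include the Liouville theorem, conformal parabolicity, polynomial growth of fundamental groups and two-sided eigenvalue estimates.
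\end{abstract}

\section{Introduction}

Let $(M^n,g)$ be a complete connected manifold, and let $\Ric$ denote the smallest eigenvalue of its Ricci tensor. The subject of this paper is the condition
\begin{equation}\label{eq:main}
\lambda_1(-\gamma\Delta+\Ric)\geq\lambda,
\end{equation}
with constants $\gamma>0$ and $\lambda\in\RR$. It means that
\begin{equation}\label{eq:form}
\int_M\big(\gamma|\D\varphi|^2+\Ric\varphi^2\big)\geq\lambda\int_M\varphi^2
\end{equation}
for all compactly supported Lipschitz $\varphi$. By \cite{FCS}, it is equivalent to the existence of a $C^2$ function
\begin{equation}\label{eq:super}
u>0\quad\text{with}\quad\gamma\Delta u\leq(\Ric-\lambda)u.
\end{equation}
We write $\kappa=\max\{-\lambda,0\}$ throughout.

The main examples come from second variation. A two-sided stable minimal hypersurface in a manifold of nonnegative sectional curvature satisfies (\ref{eq:main}) with $\gamma=\frac{n-1}n$ and $\lambda=0$, and spectral Ricci bounds are central to recent work on the stable Bernstein problem \cite{CMR,CLMS,Mazet}.

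For surfaces with $\gamma<4$ and $\lambda\geq0$, condition (\ref{eq:main}) controls the geometry at all scales. Castillon \cite{Castillon} proved quadratic area growth and conformal parabolicity. Xu \cite{Xu}, whose parameter $\beta$ is $1/\gamma$, proved isoperimetric inequalities, bi-H\"older equivalence with the round sphere, and precompactness for noncollapsed closed surfaces. In higher dimensions there are sharp global theorems on diameter, total volume and splitting \cite{APX,AX,CMMR}. Much less is known about scale-invariant local estimates, which are the basis of analysis under pointwise Ricci bounds \cite{CY,LY}.

Carron \cite{Carron1} raised the problem of extending Castillon's theorem to higher dimensions. He obtained Euclidean volume growth and Li--Yau estimates for $\gamma<\frac1{n-2}$, assuming a Euclidean Sobolev inequality and a solution of $\gamma\Delta u=-\Ric_-u$ pinched between positive constants. In the same range of $\gamma$, a conformal change by a power of $u$ produces nonnegative Bakry--\'Emery curvature \cite{CMT,CMR}. This yields the Liouville property, as in \cite{Carron2}, but the resulting estimates concern a measure and an operator that depend on $u$. Cabr\'e, Catino, Mari, Mastrolia and Roncoroni \cite{CCMMR} bound the gradient of the Green function in terms of $u$. Hong and Wang \cite{HW} prove volume bounds for sets swept out by weighted geodesics, with constants that depend on $u$ unless the center is a minimum point of $u$. Here we obtain estimates at every point and scale, with no control on $u$ and no noncollapsing assumption.

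\subsection{Geometric inequalities}

Such estimates cannot be phrased with geodesic balls $B(x,r)$. For every $\gamma>0$, local volume doubling fails when $n\geq3$, and Euclidean volume growth fails when $n\geq4$; see Examples \ref{ex:4} and \ref{ex:3}. A failure of this kind was expected in \cite{Carron1}. It is caused by curves that are very short, but too thin to be seen by functions of finite energy. We therefore measure distance and volume through such functions.

\begin{defn}\label{def}
Let $n\geq3$ and $p=2n-2$. Since $p>n$, functions in $W^{1,p}_{\mathrm{loc}}$ are continuous. Set
\[d_p(x,y)=\sup\big\{|\phi(x)-\phi(y)|:\ \phi\in W^{1,p}_{\mathrm{loc}}(M),\ \|\D\phi\|_p\leq1\big\}.\]
The capacitary volume at the point $x$ and scale $r$ is
\[V(x,r)=\inf_{\phi(x)=1}E_r(\phi),\qquad E_r(\phi)=\int_M\big(\phi^2+r^2|\D\phi|^2\big)^{p/2}.\]
Finally, set
\[\omega(x,r)=r\,V(x,r)^{-1/p},\qquad D(x,r)=\big\{y:\ d_p(x,y)<\tfrac12\omega(x,r)\big\}.\]
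\end{defn}

The distance $d_p$ is the one used by Lee, Naber and Neumayer \cite{LNN} for scalar curvature. All these objects depend only on $g$. The set $D(x,r)$ is a $d_p$-ball, labelled so that $r$ scales like a length. In $\RR^n$ one has $V(x,r)=c_nr^n$ and $D(x,r)=B(x,c_n'r)$. Put
\[\gamma_n=\frac1{n-1}+\frac1{n-2}.\]

\begin{theorem}[volume comparison]\label{thm:volume}
Let $M^n$ be complete, $n\geq3$, and suppose that (\ref{eq:main}) holds with $\gamma<\gamma_n$. There are positive constants $N<p$, $c$ and $C$, depending only on $n$ and $\gamma$, such that for all $x\in M$ the following hold in the range $\kappa r^2\leq c$.

(1) The ratio $V(x,r)/r^N$ is nonincreasing in $r$.

(2) $cV(x,r)\leq|D(x,r)|\leq CV(x,r)$. If $\lambda\geq0$, the Riemannian measure is doubling on $(M,d_p)$, with constant $C$.

(3) $V(x,r)\leq Cr^n$.
\end{theorem}

On any manifold $V(x,r)/r^p$ is nonincreasing. The content of (1) is the strict inequality $N<p$.

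\begin{theorem}[Harnack, Poincar\'e and heat kernel estimates]\label{thm:analysis}
Under the same assumptions, the following hold whenever $\kappa r^2\leq c$.

(1) If $w$ is smooth and positive on $D(x,r)$, and $|\Delta w|\leq r^{-2}w$, then
\[|\log w(y)-\log w(x)|\leq C\,\frac{d_p(x,y)}{\omega(x,r)}\leq C\qquad\text{for all }y\in D(x,cr).\]

(2) If $\phi$ is smooth on $D(x,r)$, and $\bar\phi$ is its mean over $D(x,cr)$, then
\[\int_{D(x,cr)}(\phi-\bar\phi)^2\leq Cr^2\int_{D(x,r)}|\D\phi|^2.\]

(3) The heat kernel $P_t$ of $\Delta$ satisfies
\[P_{r^2}(x,y)\leq\frac{C}{\sqrt{V(x,r)V(y,r)}}\quad(y\in M),\qquad
P_{r^2}(x,y)\geq\frac c{V(x,r)}\quad(y\in D(x,cr)).\]
\end{theorem}

\begin{remark}
In every dimension, both the monotonicity and the doubling in Theorem \ref{thm:volume} fail at $\gamma=\gamma_n$; see Example \ref{ex:sharp}. We do not claim that this range is sharp for Theorem \ref{thm:analysis} or for the corollaries below. Hyperbolic space satisfies (\ref{eq:main}) with $\gamma=\frac4{n-1}<2\gamma_n$ and $\lambda=0$, so the range for the Liouville theorem is optimal within a factor of two.
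\end{remark}

\subsection{Consequences in the nonnegative case}

The next statements do not involve $d_p$. They extend theorems of Yau, Castillon and Milnor, respectively.

\begin{cor}\label{cor:open}
Let $M^n$ be complete, $n\geq3$, with $\lambda_1(-\gamma\Delta+\Ric)\geq0$ for some $\gamma<\gamma_n$.

(1) Every positive harmonic function on $M$ is constant.

(2) $M$ is $s$-parabolic for $n\leq s\leq 2n-2$: there are compactly supported Lipschitz functions $\zeta_j$, eventually equal to $1$ on each compact set, with $\int|\D\zeta_j|^s\to0$. The case $s=n$ is conformal parabolicity.

(3) Every finitely generated subgroup of $\pi_1(M)$ has polynomial growth of degree at most $\frac{2n(n-1)}{n-2}$, and is therefore virtually nilpotent.
\end{cor}

\begin{cor}\label{cor:closed}
Suppose in addition that $M$ is closed. Let $0=\mu_0<\mu_1\leq\cdots$ be the eigenvalues of $-\Delta$. Then for all $r>0$ and $k\geq1$,
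\[c\int_M\frac{dx}{V(x,r)}\leq\#\{j:\mu_j\leq r^{-2}\}\leq C\int_M\frac{dx}{V(x,r)},\]
\[c\,k^{2/N}\mu_1\leq\mu_k\leq C\Big(\frac k{|M|}\Big)^{2/n}.\]
For fixed $n,\gamma$ and $\mu>0$, the class of such manifolds with $\mu_1\geq\mu$ is Gromov--Hausdorff precompact for the geodesic distance. This applies in particular when (\ref{eq:main}) holds with a fixed $\lambda>0$.
\end{cor}

\begin{remark}
We have $\frac{n-1}n<\gamma_n$ for $n=3,4$. Hence all the results above hold for complete two-sided stable minimal hypersurfaces in $4$- and $5$-manifolds of nonnegative sectional curvature. In Euclidean space, such hypersurfaces satisfy $\int|A|^4\zeta^4\leq C\int|\D\zeta|^4$ for compactly supported $\zeta$ \cite{SSY}. Corollary \ref{cor:open}(2) with $s=4$ then gives $A=0$. Thus the stable Bernstein theorems in $\RR^4$ \cite{CL} and $\RR^5$ \cite{CLMS} follow from this inequality and an intrinsic comparison theorem.
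\end{remark}

\subsection{The approach}

In \cite{Castillon,Xu}, condition (\ref{eq:form}) is tested with functions of the distance. We use instead the minimizer $\psi$ in the definition of $V(x,r)$. It solves an elliptic equation with absorption and a source at $x$. Testing (\ref{eq:form}) with functions of $\psi$ and $|\D\psi|$, we show that half of the flux leaving $x$ is absorbed before $\psi$ drops below a universal level. This gives Theorem \ref{thm:volume}(1) and (2). The same computation gives an $L^p$ form of the Cheng--Yau gradient estimate, with the same $p$ and the same range of $\gamma$. An $L^p$ gradient bound is a Lipschitz bound for $d_p$, and this leads to Theorem \ref{thm:analysis}. The use of point capacities to organize heat kernel estimates is analogous to Kigami's theory of resistance forms \cite{Kigami}.

The Euclidean bound is proved last. As in \cite{CCMMR,Carron1}, we compare the function $|\D G|^{(n-2)/(n-1)}$, where $G$ is a Green function, with the Green function of a Schr\"odinger operator. Here the comparison is local and is made at one well-chosen pole, which is enough once doubling is known.

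\medskip

Section \ref{sec:test} contains the two basic estimates and the proof of Theorem \ref{thm:volume}(1). Section \ref{sec:aux} describes the sets $D(x,r)$ and proves Theorem \ref{thm:volume}(2). The remaining results are proved in Section \ref{sec:dp}. The counterexamples are in Appendix \ref{sec:ex}.

\medskip

\textbf{Notations.} Outside the appendix, $M$ satisfies the assumptions of Theorem \ref{thm:volume}. Constants, including those implicit in $O(\cdot)$ and in the two-sided comparison $\asymp$, depend only on $n$ and $\gamma$ unless indicated. We write $|\cdot|$ for volume and set $\sigma=\frac{n-2}{n-1}=\frac{p-2}p$. The functions $\chi_R$ are compactly supported cutoffs with $\chi_R\uparrow1$ and $|\D\chi_R|\leq1/R$.

\section{The Method of Nonlinear Test Functions}\label{sec:test}

\subsection{The fundamental inequality}

For a smooth function $v$ on an open subset of $M$, put
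\[q=|\D v|,\qquad a=(1+q^2)^{1/2},\qquad\tau=q^2/a^2.\]
On $\{q>0\}$ define $\nu,h,X,T$ by
\[\nu=\D v/q,\qquad h=-\dv\nu,\qquad\D\log q=X\nu+T,\quad T\perp\nu.\]
Note that $\D\log a=\tau\D\log q$, that $1+q^{-2}=\tau^{-1}$, and that $\tau q^2=q^2-\tau\geq a^2-2$.

Consider the quadratic form $Q(h,\ell)=h\ell-\sigma h^2-\frac\gamma4\ell^2$ on $\RR^2$. Since $\gamma_n=\frac{4(p-1)}{p(p-2)}$,
\[Q(h,\ell)=\frac{\gamma_n-\gamma}4\,\ell^2+\sigma\Big(h-\frac\ell{p-2}\Big)\Big(\frac{p-1}{p-2}\,\ell-h\Big).\]
Hence the associated symmetric bilinear form $Q[\xi,\xi']$ is positive whenever $\xi,\xi'$ lie in the convex cone
\[\mathcal C=\big\{(h,\ell):\ 0<\ell\leq(p-2)h\leq(p-1)\ell\big\}.\]

\begin{lemma}\label{lem:fund}
Assume $\kappa\leq1$. Let $f$ be the product of $q^2$ and a positive smooth function. Suppose that on $\{q>0\}$
\[\D\log f=\ell\nu+kT,\qquad (h,\ell)=Y\xi+q\xi'+O(1/q),\]
where $\ell,k,Y$ are functions with $2\leq k\leq p-\frac32$, and $\xi,\xi'$ take values in a compact subset of $\mathcal C$ depending only on $n$. Then for every Lipschitz $\eta\geq0$ with compact support in the domain of $v$,
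\begin{equation}\label{eq:fund}
\int_{\{q>0\}}f\eta^2\Big(c(Y^2+q^2)+2Q[\xi,\xi']\,qY\Big)\leq C\int_{\{q>0\}}\frac f\tau\big(\eta^2+|\D\eta|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be the second fundamental form of the level sets of $v$. We have $\D_\nu\nu=T$ and $\dv(\D_\nu\nu)=\nu(\dv\nu)+|A|^2+\Ric(\nu,\nu)$. Since $|A|^2\geq h^2/(n-1)$,
\[\dv(h\nu+T)=|A|^2-h^2+\Ric(\nu,\nu)\geq\Ric-\sigma h^2.\]
The field $q^2(h\nu+T)=\D_{\D v}\D v-(\Delta v)\D v$ is smooth and vanishes on $\{q=0\}$. Thus $f\eta^2(h\nu+T)$ and $\varphi=\eta\sqrt f$ are Lipschitz, and their derivatives vanish almost everywhere on $\{q=0\}$. All integrals below may therefore be taken over $\{q>0\}$. The divergence theorem gives
\[\int\Ric\varphi^2\leq\int f\eta^2\big(\sigma h^2-h\ell-k|T|^2\big)-2\int f\eta\langle\D\eta,h\nu+T\rangle.\]
Also $|\D\varphi|^2=f|\D\eta+\frac\eta2(\ell\nu+kT)|^2$. Inserting both into (\ref{eq:form}), we obtain
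\begin{multline*}
\int f\eta^2\Big(Q(h,\ell)+k\big(1-\tfrac{\gamma k}4\big)|T|^2\Big)\\
\leq C\int f\Big(\eta^2+|\D\eta|^2+\big(|h|+|\ell|+|T|\big)\eta|\D\eta|\Big).
\end{multline*}
The coefficient of $|T|^2$ is at least $c$, because $\gamma_n(p-\frac32)<4$. By the hypothesis on $(h,\ell)$ and Young's inequality,
\[Q(h,\ell)\geq c(Y^2+q^2)+2Q[\xi,\xi']\,qY-Cq^{-2},\qquad|h|+|\ell|\leq C(|Y|+q+q^{-1}).\]
Another use of Young's inequality proves (\ref{eq:fund}).
\end{proof}

\subsection{An integral gradient estimate}

\begin{prop}\label{prop:CY}
Assume $\kappa r^2\leq1$. Let $w$ be smooth and positive on an open set, with $|\Delta w|\leq r^{-2}w$. Then for every Lipschitz $\zeta\geq0$ with compact support in that set,
\[\int|\D\log w|^p\zeta^p\leq Cr^{-p}E_r(\zeta).\]
\end{prop}

\begin{proof}
Rescale so that $r=1$. Take $v=\log w$ and $f=a^{p-2}\tau=a^{p-4}q^2$. Since $\Delta v=\Delta w/w-q^2$,
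\[h=X+q+O(1/q),\qquad\ell=kX,\qquad k=2+(p-4)\tau=p-2-\frac{p-4}{a^2}.\]
Hence Lemma \ref{lem:fund} applies with
\[Y=X-\frac q{p-2},\qquad\xi=(1,k),\qquad\xi'=\Big(\frac{p-1}{p-2},1\Big).\]
Here $2Q[\xi,\xi']=b+O(a^{-2})$ for a constant $b$. The error $a^{-2}q|Y|\leq|Y|$ is absorbed by Young's inequality, so
\[\int f\eta^2(cq^2+bqY)\leq C\int a^{p-2}\big(\eta^2+|\D\eta|^2\big).\]
A direct computation gives
\[\dv(a^{p-2}\D v)=(p-2)fqY+a^{p-2}\Big(\frac{\Delta w}w-\tau\Big).\]
Integrating by parts, we get $|\int f\eta^2qY|\leq C\int a^{p-2}(\eta^2+q\eta|\D\eta|)$. Using $\tau q^2\geq a^2-2$ and Young's inequality, we arrive at
\[\int a^p\eta^2\leq C\int a^{p-2}\big(\eta^2+|\D\eta|^2\big).\]
Now take $\eta=\zeta^{p/2}$ and apply H\"older's inequality.
\end{proof}

\subsection{Derivation of the monotonicity}

By strict convexity, the infimum defining $V(x,r)$ is attained at a unique $\psi=\psi_{x,r}\in W^{1,p}(M)$. Truncation shows that $0\leq\psi\leq1$. With $W=(\psi^2+r^2|\D\psi|^2)^{1/2}$, the Euler--Lagrange equation is
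\begin{equation}\label{eq:EL}
\int W^{p-2}\big(\psi\phi+r^2\langle\D\psi,\D\phi\rangle\big)=V(x,r)\,\phi(x),\qquad\phi\in W^{1,p}(M).
\end{equation}
Taking $\phi=\chi_R^p(\psi+\epsilon)^{1-p}$ bounds $\D\log(\psi+\epsilon)$ in $L^p_{\mathrm{loc}}$, uniformly in $\epsilon$. So $\psi>0$ by Morrey's inequality. The equation is then nondegenerate with natural growth, and $\psi$ is smooth on $M\setminus\{x\}$ by the regularity theory of \cite[Chapter 4]{LU}.

\begin{prop}\label{prop:absorb}
There is $c_0>0$ such that, whenever $\kappa r^2\leq1$,
\[\int_{\{\psi\geq c_0\}}W^{p-2}\psi\geq\frac12V(x,r).\]
\end{prop}

\begin{proof}
Rescale so that $r=1$, and write $V=V(x,1)$. Take $v=\log\psi$ on $M\setminus\{x\}$, and put $m=W^{p-2}\psi=\psi^{p-1}a^{p-2}$. Away from $x$, equation (\ref{eq:EL}) reads
\begin{equation}\label{eq:div}
\dv(m\D v)=m.
\end{equation}
If $F$ is Lipschitz with $F(0)=0$ and $F(1)=1$, then $\phi=F(\psi)$ in (\ref{eq:EL}) gives
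\begin{equation}\label{eq:flux}
\int m\big(F(\psi)+q^2\psi F'(\psi)\big)=V.
\end{equation}
Choose $F(\psi)=\min\{\psi^s,j\psi\}$ and let $j\to\infty$. By Fatou's lemma,
\begin{equation}\label{eq:apriori}
\int ma^2\psi^s\leq V/s\quad(0<s\leq1),\qquad\int m\leq V.
\end{equation}
Our goal is the endpoint estimate $\int ma^2\leq CV$.

\emph{Step 1: the test function.} Let $\delta\in\{0,\frac12\}$ and $f=ma^\delta\tau$. By (\ref{eq:div}),
\[h=\big(1+(p-2)\tau\big)X+(p-1)q-1/q,\]
while $\ell=kX+(p-1)q$ with $k=2+(p-4+\delta)\tau$. Thus Lemma \ref{lem:fund} applies with
\[Y=X,\qquad\xi=(1-\tau)(1,2)+\tau(p-1,p-2+\delta),\qquad\xi'=(p-1,p-1).\]
The coefficient $b=2Q[\xi,\xi']$ is a function of $q$ with $c\leq b\leq C$. Define
\[Z(q)=\int_0^qb(s)\,s\,(1+s^2)^{\delta/2-1}\,ds.\]
For both values of $\delta$ we have $0\leq Z\leq Ca^{1/2}$. Moreover $fbqX=m\langle\D v,\D Z\rangle$, so (\ref{eq:div}) gives
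\[\int f\eta^2bqX=-\int Zm\big(\eta^2+\langle\D v,\D\eta^2\rangle\big).\]
Insert this in (\ref{eq:fund}), use $\tau q^2\geq a^2-2$, and absorb the lower powers of $a$. For $\eta$ compactly supported in $M\setminus\{x\}$, the result is
\begin{equation}\label{eq:key}
c\int ma^{2+\delta}\eta^2\leq\int Zm\langle\D v,\D\eta^2\rangle+C\int m\big(\eta^2+a^\delta|\D\eta|^2\big).
\end{equation}

\emph{Step 2: finiteness.} Let $\zeta_0\geq0$ be a smooth function that vanishes near $x$ and equals $1$ outside a small ball. Apply (\ref{eq:key}) with $\delta=\frac12$ and $\eta=\psi^s\zeta$, where $\zeta=\zeta_0\chi_R$. The terms in which $\psi^s$ is differentiated are at most $Cs\int ma^{5/2}\eta^2$. Hence, for all small $s>0$,
\[\int ma^{5/2}\psi^{2s}\zeta^2\leq C\int m\psi^{2s}\big(\zeta^2+a^{1/2}|\D\zeta|^2\big),\]
with $C$ independent of $s$. By (\ref{eq:apriori}) we can let $R\to\infty$ and then $s\to0$, which gives $\int ma^2\zeta_0^2<\infty$. Since $ma^2=W^p/\psi$ is locally integrable, $\int ma^2<\infty$.

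\emph{Step 3: the uniform bound.} Let $\eta_0$ equal $1$ on $[0,\frac14]$, vanish on $[\frac12,1]$, and be linear in between. Apply (\ref{eq:key}) with $\delta=0$ and $\eta=\eta_0(\psi)\chi_R$. The terms containing $\D\chi_R$ tend to zero by Step 2. Since $Z\geq0$ and $\eta_0$ is nonincreasing, $Z\langle\D v,\D\eta_0(\psi)^2\rangle\leq0$. Therefore
\[\int_{\{\psi\leq1/4\}}ma^2\leq C\int m(1+\psi^2q^2)\leq CV.\]
Together with (\ref{eq:apriori}) for $s=1$, this gives $\int ma^2\leq C_0V$. Finally, take $F(\psi)=\big(1+\frac{\log\psi}{2C_0}\big)_+$ in (\ref{eq:flux}). We obtain $V\leq\int_{\{\psi\geq c_0\}}m+\frac12V$ with $c_0=e^{-2C_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}(1)]
We have $V(x,r)\leq V(x,Kr)\leq K^pV(x,r)$ for $K\geq1$, so $V$ is locally Lipschitz in $r$. Also $V(x,s)\leq E_s(\psi_{x,r})$, with equality at $s=r$. Thus for almost every $r$ with $\kappa r^2\leq1$,
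\[r\,\partial_rV=p\int W^{p-2}r^2|\D\psi|^2=p\Big(V-\int W^{p-2}\psi^2\Big)\leq p\Big(1-\frac{c_0}2\Big)V.\]
Take $N=p(1-c_0/2)$.
\end{proof}

\section{Auxiliary Lemmas on Balls and Cutoffs}\label{sec:aux}

From now on, radii are tacitly assumed to satisfy $\kappa r^2\leq c$. When $\kappa>0$, each argument enlarges its initial radius only by a bounded factor, so this convention is consistent after decreasing $c$ finitely many times.

Put $\alpha=1-N/p>0$. For $K\geq1$ we have
\begin{equation}\label{eq:omega}
K^\alpha\omega(x,r)\leq\omega(x,Kr)\leq K\omega(x,r),\qquad|\omega(x,r)-\omega(y,r)|\leq d_p(x,y).
\end{equation}
The first statement follows from the monotonicity of $V/r^N$ and of $V$. The second holds because $\omega(x,r)=\sup\{\phi(x):E_r(\phi)\leq r^p\}$, and each competitor has $\|\D\phi\|_p\leq1$. By Morrey's inequality $d_p$ is continuous. So $D(x,r)$ is open and contains the closure of $D(x,r/2)$.

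\begin{lemma}\label{lem:psi}
We have $\psi_{x,r}\geq\frac12$ on $D(x,r)$, and $\psi_{x,r}\leq CK^{-\alpha}$ outside $D(x,Kr)$ for $K\geq1$. Moreover $D(x,r)\subset B(x,Cr)$. In particular $D(x,r)$ is relatively compact.
\end{lemma}

\begin{proof}
Write $\psi=\psi_{x,r}$. The first claim follows from $\|\D\psi\|_p\leq1/\omega(x,r)$.

Let $0\leq\phi\leq1$ satisfy $\phi(x)=0$, $\phi(y)=1$ and $\psi\D\phi\in L^p$. Testing (\ref{eq:EL}) with $\psi\phi^p$ gives $\int(W\phi)^p\leq pr\int(W\phi)^{p-1}\psi|\D\phi|$, hence $\|W\phi\|_p\leq pr\|\psi\D\phi\|_p$. Consequently
\begin{equation}\label{eq:cacc}
\psi(y)V(y,r)^{1/p}\leq E_r(\psi\phi)^{1/p}\leq(p+1)\,r\|\psi\D\phi\|_p.
\end{equation}
Using $\psi\leq1$ and minimizing $\|\D\phi\|_p$, we get $\psi(y)\leq(p+1)\omega(y,r)/d_p(x,y)$. If $y\notin D(x,Kr)$, then (\ref{eq:omega}) gives $K^\alpha\omega(y,r)\leq\omega(y,Kr)\leq3d_p(x,y)$. This proves the second claim.

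If $y\in D(x,r)$, the left side of (\ref{eq:cacc}) is at least $\frac13V(x,r)^{1/p}$. Let $d$ be the geodesic distance and choose $\phi=\min\{d(x,\cdot)/d(x,y),1\}$. Since $\|\psi\|_p^p\leq V(x,r)$, we obtain $d(x,y)\leq3(p+1)r$.
\end{proof}

\begin{lemma}\label{lem:balls}
There is a constant $K_0\geq2$ with the following properties.

(1) If $y\in D(x,r)$, then $V(y,r)\asymp V(x,r)$, $D(y,r)\subset D(x,K_0r)$ and $D(x,r)\subset D(y,K_0r)$.

(2) $|D(x,r)|\asymp V(x,r)$.

(3) There is a Lipschitz function $0\leq\zeta_{x,r}\leq1$, compactly supported in $D(x,r)$ and equal to $1$ on $D(x,r/K_0)$, with $E_r(\zeta_{x,r})\leq CV(x,r)$. In particular,
\[\int|\D\zeta_{x,r}|^s\leq Cr^{-s}V(x,r)\qquad(1\leq s\leq p).\]

(4) If $x_0=x$ and $x_{j+1}\in D(x_j,2^{-j}r/K_0)$ for each $j$, then all $x_j$ lie in $D(x,r)$.
\end{lemma}

\begin{proof}
(1) We have $\frac12\leq\omega(y,r)/\omega(x,r)\leq\frac32$. Now use (\ref{eq:omega}) and the triangle inequality.

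(2) Lemma \ref{lem:psi} gives $|D(x,r)|\leq2^pV(x,r)$. By Proposition \ref{prop:absorb} and H\"older's inequality, $|\{\psi_{x,r}\geq c_0\}|\geq2^{-p/2}V(x,r)$. By Lemma \ref{lem:psi}, this set lies in $D(x,Kr)$ for a fixed large $K$. Replacing $r$ by $r/K$ gives the lower bound.

(3) Take $\zeta_{x,r}=\min\{(4\psi_{x,r/K_0}-1)_+,1\}$ with $K_0$ large, and apply Lemma \ref{lem:psi}. This function is constant near $x$, hence Lipschitz. The last bound follows from (2) and H\"older's inequality.

(4) As long as $x_j\in D(x,r)$, we have $d_p(x_j,x_{j+1})\leq(2^{-j}/K_0)^\alpha\omega(x,r)$. These bounds sum to less than $\frac12\omega(x,r)$ when $K_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}(2)]
The volume estimate is Lemma \ref{lem:balls}(2). If $\kappa=0$, then $\omega(x,\cdot)$ is an increasing bijection of $(0,\infty)$. So every $d_p$-ball is some $D(x,r)$, and its double lies in $D(x,2^{1/\alpha}r)$, whose volume is at most $C|D(x,r)|$.
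\end{proof}

\section{The Perspective under the Distance \texorpdfstring{$d_p$}{dp}}\label{sec:dp}

\subsection{Harnack and Poincar\'e inequalities}

\begin{proof}[Proof of Theorem \ref{thm:analysis}(1)]
Let $v=\log w$, $y\in D(x,r/K_0)$ and $L=|v(y)-v(x)|$. The function $\phi=\zeta_{x,r}\min\{|v-v(x)|,L\}$ has $\phi(x)=0$ and $\phi(y)=L$. By Proposition \ref{prop:CY} and Lemma \ref{lem:balls}(3), $\|\D\phi\|_p\leq C(1+L)/\omega(x,r)$. Hence
\[L\leq C(1+L)\,\frac{d_p(x,y)}{\omega(x,r)}.\]
For $y\in D(x,cr)$ the last quotient is at most $c^\alpha$. For small $c$, the term containing $L$ on the right is absorbed.
\end{proof}

Let $\phi$ be smooth with $|\phi|+r^2|\Delta\phi|\leq1$ on $D(x,r)$. Then the estimate just proved applies to $w=2+\phi$. By homogeneity, every smooth $\phi$ satisfies
\begin{equation}\label{eq:holder}
\osc_{D(x,\theta r)}\phi\leq C\theta^\alpha\sup_{D(x,r)}\big(|\phi|+r^2|\Delta\phi|\big),\qquad0<\theta\leq1.
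\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:analysis}(2)]
Choose a smooth open set $\Omega$ with $D(x,r/2)\subset\Omega\subset\subset D(x,r)$. Let $\mathcal R=(1-r^2\Delta)^{-1}$ on $\Omega$, with Neumann conditions if there is a boundary. Its kernel is symmetric and nonnegative, and $\mathcal R1=1$. For $f\in C_c^\infty(\Omega)$ with $|f|\leq1$, we have $|\mathcal Rf|\leq1$ and $r^2|\Delta\mathcal Rf|\leq2$. By (\ref{eq:holder}) and duality, $\|\mathcal R(y,\cdot)-\mathcal R(z,\cdot)\|_1\leq1$ for $y,z\in D(x,cr)$, if $c$ is small. Equivalently,
\[\int_\Omega\min\{\mathcal R(y,\cdot),\mathcal R(z,\cdot)\}\geq\frac12.\]
Put $J(y)=\int_\Omega\mathcal R(y,\cdot)(\phi-\phi(y))^2$. It follows that $(\phi(y)-\phi(z))^2\leq4J(y)+4J(z)$ for $y,z\in D(x,cr)$. By the spectral theorem,
\[\int_\Omega J=2\langle\phi,\phi-\mathcal R\phi\rangle\leq2r^2\int_\Omega|\D\phi|^2.\]
Integrating in $y$ and $z$ proves the inequality.
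\end{proof}

\subsection{The heat kernel}

\begin{proof}[Proof of Theorem \ref{thm:analysis}(3)]
\emph{Upper bound.} Let $\mathcal B_r$ be the $L^2$ unit ball of the spectral subspace of $-\Delta$ for $[0,r^{-2}]$. Put $S_r(y)=\sup_{\phi\in\mathcal B_r}|\phi(y)|$. This function is locally bounded by elliptic regularity. Since $r^2\Delta$ preserves $\mathcal B_r$, estimate (\ref{eq:holder}) with a fixed small $\theta$ gives
\begin{equation}\label{eq:iter}
S_r(y)\leq|D(y,\theta s)|^{-1/2}+2^{-p-2}\sup_{D(y,s)}S_r,\qquad s\leq r.
\end{equation}
Let $s_j=2^{-j}r/K_0$. For $y\in D(x,r)$ we have $|D(y,\theta s_j)|^{-1/2}\leq C_12^{jp/2}V(x,r)^{-1/2}$. Suppose that $S_r(x)\geq2C_1V(x,r)^{-1/2}$. Starting from $x_0=x$, inequality (\ref{eq:iter}) produces inductively points $x_{j+1}\in D(x_j,s_j)$ with $S_r(x_{j+1})\geq2^pS_r(x_j)$. They stay in $D(x,r)$ by Lemma \ref{lem:balls}(4), which contradicts local boundedness. Hence $S_r(x)^2\leq C/V(x,r)$.

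Now $S_r(x)^2$ is the diagonal value of the kernel of the spectral projection. Therefore
\[P_{r^2}(x,x)\leq S_r(x)^2+\sum_{j\geq0}e^{-4^j}S_{2^{-j-1}r}(x)^2\leq\frac C{V(x,r)}.\]
For $i=0,1$ we have $\Delta_y^iP_t(x,y)=\langle P_{t/3}(x,\cdot),\Delta^ie^{t\Delta/3}P_{t/3}(y,\cdot)\rangle$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:upper}
P_{r^2}(x,y)+r^2|\Delta_yP_{r^2}(x,y)|\leq C\big(V(x,r)V(y,r)\big)^{-1/2}.
\end{equation}

\emph{Lower bound.} Let $w_t=P_t(x,\cdot)$ and $p'=\frac p{p-1}$. Interpolation between $L^1$ and $L^2$ gives $\|w_t\|_{p'}\leq CV(x,\sqrt t)^{-1/p}$. Multiply the heat equation by $w^{p'-1}\chi_R^2$ and let $R\to\infty$. This yields the standard energy estimate
\[\int_t^{2t}\!\!\int_Mw_s^{p'-2}|\D w_s|^2\,ds\leq C\|w_t\|_{p'}^{p'}.\]
By H\"older's inequality, $\|\D w_s\|_{p'}^2\leq\|w_s\|_{p'}^{2-p'}\int w_s^{p'-2}|\D w_s|^2$. Hence
\[\int_t^{2t}\|\D w_s\|_{p'}\,ds\leq C\sqrt t\,\|w_t\|_{p'}\leq C\omega(x,\sqrt t).\]
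Sum over dyadic time intervals using (\ref{eq:omega}). With $\zeta=\zeta_{x,Kr}$ we obtain
\[1-\int_Mw_{r^2/2}\,\zeta=\int_0^{r^2/2}\!\!\int_M\langle\D w_s,\D\zeta\rangle\,ds\leq C\,\frac{\omega(x,r)}{\omega(x,Kr)}\leq CK^{-\alpha}.\]
Fix $K$ so that the right side is at most $\frac12$. Then
\[P_{r^2}(x,x)=\|w_{r^2/2}\|_2^2\geq\frac1{4|D(x,Kr)|}\geq\frac c{V(x,r)}.\]
By (\ref{eq:holder}) and (\ref{eq:upper}), the bound extends to $y\in D(x,cr)$ after decreasing $c$.
\end{proof}

\subsection{The Euclidean volume bound}

Write $\Theta(x,r)=V(x,r)/r^n$.

\begin{lemma}\label{lem:pick}
There is a constant $\Theta_0$ with the following property. If $\Theta(y,s)\leq2\Theta(x,r)$ for all $y\in D(x,r)$ and $s\leq r/2$, then $\Theta(x,r)\leq\Theta_0$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$; thus $\kappa\leq c$. Write $V=V(x,1)$. The hypothesis becomes
\begin{equation}\label{eq:hyp}
V(y,s)\leq2Vs^n\qquad\big(y\in D(x,1),\ s\leq\tfrac12\big).
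\end{equation}

\emph{Step 1: choice of a pole.} By (\ref{eq:hyp}) and Lemma \ref{lem:balls}(2), there is $c_1>0$ such that $D(x,c_1)$ occupies at most half of the inner ball in the Poincar\'e inequality for $D(x,1)$. Choose a smooth open set $\Omega$ with $D(x,c_1/2)\subset\Omega\subset\subset D(x,c_1)$. Then
\begin{equation}\label{eq:FK}
\int\phi^2\leq C\int|\D\phi|^2,\qquad\phi\in W_0^{1,2}(\Omega).
\end{equation}
Let $\mathcal L=-\Delta+\sigma\Ric$. By (\ref{eq:form}), $\mathcal L\geq-(1-\sigma\gamma)\Delta-\sigma\kappa$, and $\sigma\gamma_n<1$. Since $\kappa$ is small, both $-\Delta$ and $\mathcal L$ have first Dirichlet eigenvalue at least $c$ on $\Omega$. Their Dirichlet Green functions $G_y$ and $\Gamma_y$ are therefore nonnegative, and $\int_\Omega\int_\Omega(G_y+\Gamma_y)\,dy\leq C|\Omega|\leq CV$.

Put $c_2=c_1/(2K_0)$. Since $|D(x,c_2)|\geq cV$, there is $y\in D(x,c_2)$ for which $G=G_y$ and $\Gamma=\Gamma_y$ satisfy
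\begin{equation}\label{eq:L1}
\int_\Omega(G+\Gamma)\leq C.
\end{equation}
Note that $D(y,c_2)\subset\Omega$.

\emph{Step 2: estimates on annuli.} For $s\leq c_2/2$, let $A_s=D(y,s)\setminus D(y,s/K_0)$. We claim that
\begin{equation}\label{eq:annulus}
\|\D G\|_{L^p(A_s)}\leq C_sV^{1/p-1},
\end{equation}
where $C_s$ depends also on $s$. By (\ref{eq:omega}), there is a constant $\theta>0$ such that $D(z,\theta s)\subset\Omega\setminus\{y\}$ for every $z\in A_s$. The function $G+1/V$ is positive and harmonic on this ball. By Theorem \ref{thm:analysis}(1) and (\ref{eq:L1}), it is at most $C_s/V$ on $D(z,\theta's)$, for some fixed $\theta'\leq\theta/K_0$. Proposition \ref{prop:CY}, with the cutoff $\zeta_{z,\theta s}$, then gives the bound (\ref{eq:annulus}) on $D(z,\theta's)$.

Take a maximal disjoint family of balls $D(z_i,\theta's/K_0^2)$ with $z_i\in A_s$. Each lies in $\Omega$ and has volume at least $V/C_s$, so there are at most $C_s$ of them. By Lemma \ref{lem:balls}(1), the balls $D(z_i,\theta's)$ cover $A_s$. This proves the claim.

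\emph{Step 3: removing the singularity.} Bochner's formula and the refined Kato inequality give $\mathcal L|\D G|^\sigma\leq0$ away from $y$ and from the critical points of $G$. As $d=d(y,\cdot)\to0$, both $|\D G|^\sigma$ and $\Gamma$ are asymptotic to positive dimensional multiples of $d^{2-n}$. So, for a dimensional constant $C_n$, the function
\[U=\big(|\D G|^\sigma-C_n\Gamma\big)_+^{1/\sigma}\]
vanishes near $y$. In the component of $\Omega$ containing $y$ we have $\Gamma>0$, so $U$ also vanishes near the critical points of $G$. On the other components $U=0$. Thus $U$ is locally Lipschitz in $\Omega$. On $\{U>0\}$ it is $C^2$ and satisfies $\mathcal LU^\sigma\leq0$, that is,
\[\Delta U\geq\Ric U+\frac{|\D U|^2}{(n-1)U}.\]
Let $\zeta=\zeta_{y,c_2/2}$. Multiply by $(U-\epsilon)_+\zeta^2$, integrate, and let $\epsilon\to0$:
\[\int\Big(\Ric U^2+\frac n{n-1}|\D U|^2\Big)\zeta^2\leq-2\int U\zeta\langle\D U,\D\zeta\rangle.\]
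Combine this with (\ref{eq:form}) for $\varphi=U\zeta$. Since $\gamma<\gamma_n\leq\frac n{n-1}$, we get
\[\int|\D(U\zeta)|^2\leq C\int U^2|\D\zeta|^2+C\kappa\int U^2\zeta^2.\]
Now use (\ref{eq:FK}), the smallness of $\kappa$, and $U\leq|\D G|$. As $p\geq4$, H\"older's inequality and (\ref{eq:annulus}) give
\begin{equation}\label{eq:U}
\int U^2\zeta^2\leq C\int|\D G|^2|\D\zeta|^2\leq CV^{2/p-2}\,V^{2/p}\,V^{1-4/p}=C/V.
\end{equation}

\emph{Step 4: the flux at a small scale.} Let $s\leq c_2/(2K_0)$, so that $\zeta=1$ on $D(y,s)$. We have
\[1=\int\langle\D G,\D\zeta_{y,s}\rangle.\]
Split the integral using the set $F=\{\Gamma>V^{-\sigma}\}$. Outside $F$ we have $|\D G|\leq C(U+1/V)$. By (\ref{eq:U}), Lemma \ref{lem:balls}(3) and (\ref{eq:hyp}), this part is at most
\[CV^{-1/2}\|\D\zeta_{y,s}\|_2\leq Cs^{(n-2)/2}.\]
Fix $s=s(n,\gamma)$ so that this is at most $\frac12$. By (\ref{eq:L1}), $|F|\leq CV^\sigma$. Estimating the remaining part by (\ref{eq:annulus}), we find
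\[\frac12\leq\|\D G\|_{L^p(A_s)}\|\D\zeta_{y,s}\|_p\,|F|^{1-2/p}\leq CV^{-(1-\sigma)(1-2/p)}.\]
This bounds $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}(3)]
Suppose $\Theta(x,r)>\Theta_0$. Starting from $(x_0,r_0)=(x,r)$, Lemma \ref{lem:pick} gives $x_{j+1}\in D(x_j,r_j)$ and $r_{j+1}\leq r_j/2$ with $\Theta(x_j,r_j)\geq2^j\Theta_0$. By Lemma \ref{lem:balls}(4), the points $x_j$ lie in the relatively compact set $D(x,K_0r)$. On the other hand, the competitor $(1-d(y,\cdot)/s)_+$ shows that $V(y,s)\leq C|B(y,s)|$. So $\Theta(y,s)$ is bounded for $y$ in a compact set and $s\leq r$, a contradiction.
\end{proof}

\subsection{The nonnegative case}

Here $\kappa=0$, so there is no restriction on the radii, and the sets $D(x,r)$ exhaust $M$ as $r\to\infty$.

\begin{proof}[Proof of Corollary \ref{cor:open}]
(1) Let $r\to\infty$ in Theorem \ref{thm:analysis}(1), noting that $\omega(x,r)\to\infty$.

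(2) Lemma \ref{lem:balls}(3) and Theorem \ref{thm:volume}(3) give $\int|\D\zeta_{x,r}|^s\leq Cr^{n-s}\leq C$ for $r\geq1$. The gradients of the functions $\zeta_{x,K_0^i}$ are carried by disjoint sets. Hence $\zeta_j=\frac1j\sum_{i=j+1}^{2j}\zeta_{x,K_0^i}$ satisfies $\int|\D\zeta_j|^s\leq Cj^{1-s}$.

(3) We use Milnor's counting argument. Condition (\ref{eq:super}) lifts to the universal cover, where we now work. Theorem \ref{thm:volume} gives $\omega(x,r)\geq cr^{1-n/p}$ and $|D(x,r)|\leq Cr^n$. Thus a $d_p$-ball of radius $R$ has volume at most $CR^{np/(p-n)}$. Deck transformations preserve $d_p$ and volume. Fix a small neighborhood of $x$ whose translates are disjoint. Its translates by words of length at most $k$ in a finite generating set lie in a $d_p$-ball of radius $Lk$, with $L$ independent of $k$. This gives polynomial growth of degree at most $\frac{np}{p-n}=\frac{2n(n-1)}{n-2}$. Finitely generated groups of polynomial growth are virtually nilpotent \cite{Gromov}.
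\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Put $I(r)=\int_MV(x,r)^{-1}dx$ and $\mathcal N(r)=\#\{j:\mu_j\leq r^{-2}\}$. Then $I(r)\leq I(r/K)\leq K^NI(r)$ for $K\geq1$. Theorem \ref{thm:analysis}(3) gives $\sum_je^{-\mu_jr^2}\asymp I(r)$. Hence $\mathcal N(r)\leq CI(r)$, and
\[cI(r)\leq\mathcal N(r/K)+e^{-K^2/2}\sum_je^{-\mu_jr^2/2}\leq\mathcal N(r/K)+Ce^{-K^2/2}I(r).\]
A fixed large $K$ shows that $\mathcal N\asymp I$. The upper bound for $\mu_k$ follows from $I(r)\geq c|M|r^{-n}$. Since $\mathcal N(2\mu_1^{-1/2})=1$, we also have
\begin{equation}\label{eq:I}
I(r)\leq C\max\big\{1,(\mu_1r^2)^{-N/2}\big\}.
\end{equation}
Taking $r=\mu_k^{-1/2}$ gives the lower bound for $\mu_k$.

Each geodesic ball $B(x,\epsilon)$ contains $D(x,c\epsilon)$, which contributes a definite amount to $I(c\epsilon)$ by Lemma \ref{lem:balls}. So (\ref{eq:I}) bounds the number of disjoint $\epsilon$-balls in terms of $\epsilon$ and $\mu$. As $M$ is connected, it bounds the diameter as well. Gromov's criterion gives precompactness.

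Finally, suppose $\lambda>0$, and let $w$ be an eigenfunction for $\mu_1$. Since $\gamma<\frac n{n-1}$, the refined Kato inequality gives $\gamma|\D|\D w||^2\leq|\D^2w|^2+C(\Delta w)^2$. Bochner's formula and (\ref{eq:form}) with $\varphi=|\D w|$ then yield $\lambda\int|\D w|^2\leq C\int(\Delta w)^2$. Thus $\mu_1\geq c\lambda$.
\end{proof}

\appendix

\section{Counterexamples}\label{sec:ex}

The first two examples show that geodesic balls cannot replace the sets $D(x,r)$. Both shorten a line, in the spirit of the scalar curvature constructions in \cite{KX,LNN}. Fix any $\gamma>0$.

\begin{example}\label{ex:4}
Let $n\geq4$. On $\RR^{n-1}\times\RR$ consider
\[g=|dy|^2+(1+|y|^2)^\epsilon dz^2,\qquad0<\epsilon<1.\]
Then $\Ric\geq-C\epsilon|y|^{-2}$. Since $\dv(y/|y|^2)\geq(n-3)|y|^{-2}$, we have the Hardy inequality
\[\int\frac{\varphi^2}{|y|^2}\leq\frac4{(n-3)^2}\int|\D\varphi|^2.\]
So (\ref{eq:main}) holds with $\lambda=0$ when $\epsilon$ is small. Travelling along the axis shows that $B(0,R)\supset\{|y|,|z|<R/2\}$. Hence $|B(0,R)|\geq cR^{n+\epsilon}$. If $x=(y,0)$ with $|y|=R\geq1$, then $|B(x,R/2)|\leq CR^n$, while $B(x,2R)\supset B(0,R)$. Thus both Euclidean growth and doubling fail.
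\end{example}

\begin{example}\label{ex:3}
On $\RR^3$, in cylindrical coordinates, consider
\[g=d\rho^2+e^{2w}dz^2+\rho^2e^{-2w}d\theta^2.\]
Here $w=w(\rho)$ vanishes near the axis and is constant for $\rho\geq\frac12$. For $\rho<\frac12$ we prescribe
\[\rho w'=\epsilon\,\chi(\log t)/t,\qquad t=\log(1/\rho),\]
where $0\leq\chi\leq1$ is smooth, supported in $[L,4L]$, equal to $1$ on $[2L,3L]$, and $|\chi'|\leq1$. The Ricci eigenvalues are $2w'(1/\rho-w')\geq0$ and $\pm(\rho w')'/\rho$. Hence $\Ric\geq-2\epsilon(\rho t)^{-2}$ on $\{\rho<\frac12\}$, and $g$ is flat elsewhere. The volume form is Euclidean, so the logarithmic Hardy inequality in the plane gives
\[\int_{\{\rho<1/2\}}\frac{\varphi^2}{(\rho t)^2}\leq C\int\big(|\partial_\rho\varphi|^2+\varphi^2\big).\]
Thus (\ref{eq:main}) holds with $\lambda=-1$, for a small $\epsilon$ independent of $L$. Put $s=\exp(-e^L)$. Then $w\geq\epsilon L$ on $\{\rho\geq s\}$. At a point $x$ with $\rho=2s$ we have $|B(x,s)|\leq Ce^{-\epsilon L}s^3$ and $|B(x,4s)|\geq cs^3$. Letting $L\to\infty$, we see that there is no uniform local doubling constant.
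\end{example}

The last example shows that the range of $\gamma$ in Theorem \ref{thm:volume} is sharp.

\begin{example}\label{ex:sharp}
Let $b=(n-2)\gamma_n=\frac{p-1}{n-1}>1$. Consider a smooth metric $g=d\rho^2+f(\rho)^2g_{S^{n-1}}$ on $\RR^n$, with origin $o$. The function $u=f^{-1/\gamma_n}$ satisfies
\[\gamma_n\frac{\Delta u}u=-\frac{f''}f-(n-2)\Big(1-\frac1b\Big)\frac{(f')^2}{f^2}.\]
The Ricci eigenvalues are $-(n-1)f''/f$ and $-f''/f+(n-2)(1-(f')^2)/f^2$. If $f^{1/b}$ is concave and $|f'|\leq1$, it follows that $\gamma_n\Delta u\leq\Ric u$ away from $o$. A point has zero $2$-capacity, so $\lambda_1(-\gamma_n\Delta+\Ric)\geq0$.

Given a large $L$, take $\epsilon$ small, and let $f^{1/b}$ be a regularized minimum of the three concave functions
\[\rho^{1/b},\qquad\epsilon^{1/b}(1+\rho),\qquad\epsilon^{1/b}(1+L).\]
Then $f^{1/b}$ is concave, $0\leq f'\leq1$, $f\leq1$, and $f=\rho$ near $0$. Put $J(R)=\big(\int_0^Rf^{-1/b}\big)^{1-1/p}$. For $2\leq R\leq L$,
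\[|B(o,R)|\asymp\epsilon^{n-1}R^p,\qquad J(R)^p\asymp\epsilon^{1-n}(\log R)^{p-1}.\]
By H\"older's inequality, the largest oscillation on $B(o,R)$ of a radial function with $\|\D\phi\|_p=1$ is a dimensional multiple of $J(R)$. The minimizer $\psi_{o,L}$ is radial by uniqueness. Either it stays above $\frac12$ on $B(o,L)$, or it oscillates there by at least $\frac12$. In both cases
\[V(o,L)\geq c\,\epsilon^{n-1}L^p(\log L)^{1-p},\]
whereas $V(o,2)\leq C\epsilon^{n-1}$. So Theorem \ref{thm:volume}(1) fails for every fixed $N<p$.

Doubling fails too. Radial functions give $d_p(o,y)\geq cJ(\rho(y))$. Comparing a function with its spherical mean, by Morrey's inequality at the scale $f(\rho(y))\leq1$, gives $d_p(o,y)\leq CJ(\rho(y))+C$. Since $J(L)\leq CJ(\sqrt L)$, some $d_p$-ball inside $B(o,\sqrt L)$ has a bounded multiple containing $B(o,L)$. The ratio of their volumes is at least $cL^{p/2}$.
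\end{example}

\end{document}
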